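\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\iHom}{\underline{\mathrm{Hom}}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Spd}{\mathrm{Spd}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\Act}{\mathrm{Act}}
\newcommand{\IndCoh}{\mathrm{IndCoh}}
\newcommand{\Dmot}{\mathcal D_{\mathrm{mot}}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
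\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}

\title[The motives in the geometrization of local Langlands]{The motives in the geometrization of the local Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We determine the motives that occur in Scholze's motivic geometrization \cite{Mot} for $\mathrm{GL}_n$: the motives of all spaces of local shtukas are mixed Tate, up to one invertible motive for each Bernstein component. The same holds for any quasisplit group whose cuspidal $\ell$-adic sheaves behave as conjectured. In particular, the $\ell$-adic categorical local Langlands conjecture, for a single $\ell$, implies its motivic form.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix a nonarchimedean local field $E$ of residue characteristic $p$, an algebraic closure $k$ of its residue field, and a quasisplit reductive group $G$ over $E$. In \cite{FS}, the smooth representations of the groups $G_b(E)$, $b\in B(G)$, are assembled into a category of $\ell$-adic sheaves on $\Bun_G$, on which the representations $V$ of $\widehat G$ act through Hecke operators $T_V$. Scholze \cite{Mot} has lifted this theory to motivic sheaves, and deduced that the resulting $L$-parameters do not depend on $\ell$. His argument needs no knowledge of the motives on $\Bun_G$. These are the stalks of Hecke operators, that is, the motives of spaces of local shtukas, and the motives that glue the strata. A priori they are arbitrary objects of Voevodsky's category over $k$, and might even have summands with no cohomology. In this paper we compute them.

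We use coefficients in $\Lambda=\overline{\mathbb Q}$. Let $\cD=\Dmot(k,\Lambda)$, and let $\cT\subset\cD$ be the category of mixed Tate motives; over $k$, these are just the direct sums of objects $\Lambda(n)[i]$. By a \emph{component} $\fs$ of $\Bun_G$ we mean an element $b\in B(G)$ together with a Bernstein component of $G_b(E)$. The restriction of a motivic sheaf $A$ to the stratum $i_b:\Bun_G^b\to\Bun_G$ is a motive over $k$ with a smooth action of $G_b(E)$, and we write $A_\fs\in\cD$ for the motive underlying its $\fs$-part.

\begin{theorem}\label{thm:A} Let $G$ be a product of Weil restrictions of general linear groups. One can attach to each component $\fs$ an invertible motive $\Theta_\fs\in\cD$ with the following property. For all components $\fs,\ft$, all representations $\rho$ of $G_b(E)$ in $\fs$, and all $V$,
\[
(T_V i_{b!}\rho)_\ft,\quad (i_{b\ast}\rho)_\ft\ \in\ \Theta_\ft\otimes\Theta_\fs^{-1}\otimes\cT .
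\]
\end{theorem}

For $b=1$, minuscule $V$ and compactly induced $\rho$, this describes the motive with compact supports of every Rapoport--Zink space of EL type, at every level. There is no restriction on $p$ or on the depth, and no conjecture on algebraic cycles is used.

For general $G$, we need only one piece of information, and it is $\ell$-adic. Fix a pinning of $G$ and an additive character of $E$, so that all standard Levi subgroups have Whittaker data. A semisimple $L$-parameter $\varphi$ is called supercuspidal if it factors through no proper parabolic. In this case the representations $\chi$ of its centralizer $S_\varphi$ act by functors $\Act_\chi$ on the representations with parameter $\varphi$, see \cite[Section X.2]{FS}.

\begin{definition}\label{def:C} The group $G$ satisfies $\mathrm{(C)}$ if for some $\ell\neq p$ the following holds, with $\Ql$-coefficients, for every standard Levi $M\subset G$, including $M=G$.
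\begin{enumerate}
\item[{\rm (a)}] Let $b\in B(M)$ be basic and let $\pi$ be an irreducible supercuspidal representation of $M_b(E)$. If the geometric constant terms of $i_{b!}\pi$ along all proper parabolics vanish, then the parameter of $\pi$ is supercuspidal.
\item[{\rm (b)}] If a supercuspidal parameter $\varphi$ occurs for some $M_b(E)$, then it is the parameter of exactly one generic irreducible representation $\pi_\varphi$ of $M(E)$. Every irreducible representation of any $M_b(E)$ with parameter $\varphi$ occurs in $\Act_\chi(\pi_\varphi)$ for some irreducible $\chi$, and $\pi_\varphi$ itself occurs only for $\chi=1$.
\end{enumerate}
\end{definition}

Part (a) is a conjecture of Hamann--Hansen--Scholze and Takaya, see \cite[Section 1.3]{HHS}, and part (b) is contained in \cite[Conjecture X.2.2]{FS}. For the groups in Theorem~\ref{thm:A}, both follow quickly from the classical local Langlands correspondence.

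By a \emph{realization} we mean a $\Lambda$-linear colimit-preserving symmetric monoidal functor $r:\cD\to\cD(F)$, for a field $F\supset\Lambda$, with $r(\Lambda(1))\cong F$. Examples are $\ell$-adic and rigid cohomology.

\begin{theorem}\label{thm:B} Assume that $G$ satisfies $\mathrm{(C)}$. There are invertible motives $\Theta_\fs$ such that the category
\[
\cE_G=\{A\in\Dmot(\Bun_G,\Lambda)\mid A_\fs\in\Theta_\fs\otimes\cT\text{ for all }\fs\}
\]
has the following properties.
\begin{enumerate}
\item[{\rm (i)}] It is stable under Hecke operators, and under the spectral action.
\item[{\rm (ii)}] The functor $\cE_G\otimes_\cT\cD\to\Dmot(\Bun_G,\Lambda)$ is an equivalence.
\item[{\rm (iii)}] For any realization $r$ and all $A,B\in\cE_G$ with $A$ compact, the map
\[
\bigoplus_{n\in\mathbb Z}\Hom(A,B(n)[i])\otimes_\Lambda F\to\Hom(rA,rB[i])
\]
is an isomorphism, the right side being taken in $\Dmot(\Bun_G,\Lambda)\otimes_\cD\cD(F)$.
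\end{enumerate}
\end{theorem}

Part (iii) is the analogue on $\Bun_G$ of the conjectures of Tate, Beilinson and Parshin: all cohomology classes come from motivic cohomology, and no motivic class is lost. Part (ii) gives one graded $\overline{\mathbb Q}$-linear category, with its spectral action, from which the categories for all cohomology theories arise by forgetting the grading and extending scalars.

Let $\Par_G$ be the stack of $L$-parameters from \cite[Definition 4.3]{Mot}. With our coefficients it lives over $\ast/\mathbb G_m$, whose quasicoherent sheaves form the category $\cT$.

\begin{theorem}\label{thm:C} Assume that, for one $\ell\ne p$, the categorical conjecture \cite[Conjecture X.1.4]{FS} holds with $\Ql$-coefficients for all standard Levi subgroups of $G$. Then $G$ satisfies $\mathrm{(C)}$, and there is a $\cD$-linear equivalence
\[
\Dmot(\Bun_G,\Lambda)\cong\IndCoh(\Par_G)\otimes_\cT\cD
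\]
that commutes with the spectral action and takes the Whittaker sheaf to the structure sheaf.
\end{theorem}

For $\mathrm{GL}_n$ over a $p$-adic field, Hansen--Mann \cite{HM} have reduced the hypothesis to a compatibility of Whittaker coefficients with Eisenstein series. Finally, principal series of any depth can be treated with no hypothesis.

\begin{theorem}\label{thm:D} Let $G$ be any quasisplit group. Let $\fs$ and $\ft$ be principal series components of quasisplit groups $G_b(E)$ and $G_{b'}(E)$. Then $(T_Vi_{b!}\rho)_\ft$ is mixed Tate for all $\rho$ in $\fs$ and all $V$.
\end{theorem}

\begin{remark} We do not prove (C) for general $G$, and we do not identify the motives $\Theta_\fs$. They cannot all be trivial, as the Lubin--Tate tower for $\mathrm{GL}_2$ has cohomology of odd weight. We expect that, up to Tate twist and shift, each of them is either trivial or a summand of $H^1$ of a supersingular elliptic curve.
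\end{remark}

The proof uses the pairing $\langle A,B\rangle=R\Gamma_c(\Bun_G,A\otimes B)$. For two Eisenstein series, this is an integral over a space of pairs of parabolic reductions, which we express through Levi subgroups. By induction it is mixed Tate. On the other hand, it can be computed stratum by stratum, and then each supercuspidal component contributes the tensor product of two unknown multiplicity motives. If a nonzero tensor product is mixed Tate, then both factors are mixed Tate up to an invertible motive. This takes the place of any explicit knowledge of wildly ramified covers. Supercuspidal parameters are invisible to Eisenstein series. For these, we exclude summands without cohomology by means of a nilpotence theorem of Bergman--Isaacs \cite{BI}.

We build on the mixed Tate properties of affine Grassmannians found by Richarz--Scholbach \cite{RS} and Cass--van den Hove--Scholbach \cite{CvdHS}, in the form given in \cite[Section 5]{Mot}. The decomposition of Section~\ref{sec:geom} by relative position is the geometric form of the classical computation of constant terms. For the Borel it was studied by Braverman--Gaitsgory \cite[Section 10]{BG}, and on the Fargues--Fontaine curve by Hamann \cite{Ham}. The use of Tate motives to grade a category of sheaves follows Soergel--Wendt \cite{SW}.

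\section{Basic results}

Write $\cC_G=\Dmot(\Bun_G,\Lambda)$. The category $\cD$ is Voevodsky's \cite[Section 11]{Berk}, so it is generated by dualizable objects and its unit is compact. As the higher $K$-theory of $k$ is torsion, $\cT$ is the category of graded complexes of $\Lambda$-vector spaces. Unless stated otherwise, $r$ is the $\ell$-adic realization. Base change along $r$ takes $\cC_G$ to the category of \cite{FS}, and takes the six functors to those used in \cite{HHS}.

The word \emph{twist} will mean a Tate twist together with a shift. For a class $\mathcal S$ of objects, $[\mathcal S]$ is the smallest full subcategory that contains $\mathcal S$ and is stable under colimits and twists. It is also stable under extensions and summands. All our stratifications are given by closed substacks, whose complements are partially proper, so excision is available.

Call $\delta\in\cC_G$ a \emph{modulus sheaf} if its restriction to each stratum is zero or a twist of an unramified character. Suppose that the vector bundle attached to a representation of $G$ has only positive, or only negative, slopes over an open substack of $\Bun_G$. Then the relative dualizing sheaf of its Banach--Colmez space is pulled back from a modulus sheaf. Indeed, the underlying motive is a twist of $\Lambda$ by the proof of \cite[Proposition 2.3]{Mot}, and the character can be read off from the realization, where it is computed in \cite[Proposition 2.4]{HI}.

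For each component $\fs$, choose a finitely generated projective generator $P_\fs$ of the corresponding block of $G_b(E)$, and put $\Delta_\fs=i_{b!}P_\fs$. The contragredient component is $\fs^\vee$. We call $\fs$ \emph{cuspidal} if $b$ is basic and the block is supercuspidal.

\begin{lemma}\label{lem:comp} For $A\in\cC_G$ and an invertible $\Theta\in\cD$, the following are equivalent.
\begin{enumerate}
\item[{\rm (i)}] $A_\fs\in\Theta\otimes\cT$.
\item[{\rm (ii)}] $\langle A,\Delta_{\fs^\vee}\rangle\in\Theta\otimes\cT$.
\item[{\rm (iii)}] The extension by zero of the $\fs$-part of $i_b^\ast A$ lies in $[\Delta_\fs\otimes\Theta]$.
\end{enumerate}
\end{lemma}

\begin{proof} By \cite[Theorem 3.1]{Mot}, the $\fs$-part of $i_b^\ast A$ amounts to a module $N\in\cD$ over the $\Lambda$-algebra $\mathrm{End}(P_\fs)$. The bar resolution shows that (iii) is equivalent to $N\in\Theta\otimes\cT$. On $\Bun_G^b$, the functor $R\Gamma_c$ is given by $G_b(E)$-coinvariants after tensoring with a modulus sheaf. So, up to twist, the motives in (i) and (ii) arise by tensoring $N$ with a projective generator. Each of them is therefore a summand of a sum of copies of $N$, and conversely.
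\end{proof}

Let $C$ be a completed algebraic closure of $E$. By \cite[Theorem 4.2]{Mot}, after a choice of roots of a uniformizer, an object of $\Dmot(\Div^1,\Lambda)$ is an object of $\cD$ with an action of the Weil--Deligne group. Let $\omega$ be the functor that forgets the action. It is symmetric monoidal, and factors through the restriction to $\Spd\,C$.

\begin{lemma}\label{lem:div} Let $\mathcal F\in\Dmot(\Div^1,\Lambda)^{\otimes_\cD I}$, and let $Z\subset\Div^I$ be a stratum of the stratification by partial diagonals. Then $R\Gamma_c(Z,\mathcal F)\in[\omega^{\otimes I}\mathcal F]$.
\end{lemma}

\begin{proof} By excision we can replace $Z$ by a closed partial diagonal $\Div^J$. Restricting to it does not change the underlying motive. As $\Div^1$ is proper, $R\Gamma_c(\Div^1,-)$ is the cohomology of the Weil--Deligne group. This is computed by passing to the summand of inertia invariants and then taking two fibres, for the monodromy and for Frobenius. Apply this once for each $j\in J$.
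\end{proof}

Write $\cO=B_{\mathrm{dR}}^+$, with uniformizer $\xi$. A \emph{Tate kernel} is a sheaf $K$ on the local Hecke stack over $\Div^1$ with bounded support, whose stalks at the points $\xi^\mu$ over $\Spd\,C$ are dualizable and mixed Tate. By \cite[Proposition 3.2]{Mot} it defines a Hecke operator
\[
\widetilde T_K:\cC_G\to\cC_G\otimes_\cD\Dmot(\Div^1,\Lambda),
\]
and we put $T_K=\omega\widetilde T_K$. For the Satake sheaves this gives the operators $T_V$. By \cite[Proposition 5.5]{Mot}, every $T_K$ is a finite successive extension of twists of operators $T_V$.

The functor $T_V$ has $T_{V^\vee}$ as left and right adjoint. It is conservative for $V\neq0$, since the identity is a summand of $T_{V^\vee}T_V$. Exchanging the two bundles in the Hecke stack gives a representation $V^t$ with $\langle T_VA,B\rangle=\langle A,T_{V^t}B\rangle$.

Let $X$ be the lattice dual to the $E$-rational characters of $G$. The map
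\[
\Bun_{\mathbb G_m}=\bigsqcup\ast/E^\times\to\ast/\mathbb Z
\]
yields an $X$-torsor on $\Bun_G$, and hence a sheaf $\Lambda[X]$ attached to the regular representation. The two pullbacks of this torsor to the Hecke stack over $\Spd\,C$ are isomorphic, as modifying a line bundle there means tensoring it with some $\cO(d)$. Thus
\begin{equation}\label{eq:twist}
T_V(A\otimes\Lambda[X])\cong T_V(A)\otimes\Lambda[X].
\end{equation}

For a standard parabolic $P$ with Levi $M$, consider the maps $\mathfrak p:\Bun_P\to\Bun_G$ and $\mathfrak q:\Bun_P\to\Bun_M$. Set $\Eis_P=\mathfrak p_!\mathfrak q^\ast$ and $\CT_P=\mathfrak q_!\mathfrak p^\ast$, so that
\[
\langle\Eis_PA,B\rangle=\langle A,\CT_PB\rangle .
\]

\begin{lemma}\label{lem:std} If $\fs$ is not cuspidal, there are a proper standard parabolic $P$ and a component $\ft$ of $\Bun_M$ with $[\Eis_P\Delta_\ft]=[\Delta_\fs]$. If $b$ is not basic, the same holds with $i_{b\sharp}P_\fs$ in place of $\Delta_\fs$, where $i_{b\sharp}$ is the left adjoint of $i_b^\ast$.
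\end{lemma}

\begin{proof} This is standard, cf.~\cite{HI}, \cite{HHS}. Let $b$ be nonbasic. Then $G_b=M_{b_M}$ for a basic $b_M$ in a proper Levi. For the Harder--Narasimhan reduction, $\mathfrak q^{-1}(\Bun_M^{b_M})$ is $\Bun_G^b$, and $\Eis_P$ gives $i_{b!}$. For the opposite reduction, conjugated to be standard, it is the chart $\mathcal M_b$. Then $\Eis_P$ gives $i_{b\sharp}$ up to a modulus sheaf, by the proof of \cite[Theorem 3.1]{Mot}.

If $b$ is basic, a parabolic $P_b\subset G_b$ comes from some $P$ and $b_M$ with $\mathfrak q^{-1}(\Bun_M^{b_M})=\ast/P_b(E)$. Here $\Eis_P$ is parabolic induction followed by $i_{b!}$. By a theorem of Bernstein, a projective generator of the cuspidal support induces to a projective generator of $\fs$.
\end{proof}

\begin{proposition}\label{prop:filt} The functors $T_V\Eis_P$ and $\CT_PT_V$ have finite filtrations whose graded pieces are twists of $\Eis_PT_{V_\theta}$ and $T_{V_\theta}\CT_P$, respectively. Here $V_\theta$ runs through the isotypic parts of $V|_{\widehat M}$ for the center of $\widehat M$.
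\end{proposition}

\begin{proof} Work over $\Spd\,C$. Both functors are given by the stack of $P$-bundles together with a modification of the induced $G$-bundle. Stratify it by the components of $\Gr_P$, as in \cite[Proposition VI.3.1]{FS}. The strata are open and closed parts of the Hecke stack of $P$. On these, forget one of the two $P$-bundles but keep its $M$-bundle. The direct image of the Satake sheaf under this map is its constant term on $\Gr_M$. It is $P(\cO)$-equivariant, and the pro-unipotent kernel of $P(\cO)\to M(\cO)$ can be ignored. Now use that the motivic Satake equivalence \cite[Theorem 5.7]{Mot} is compatible with constant terms.
\end{proof}

The invertible motives come from the next lemma.

\begin{lemma}\label{lem:tensor} Let $N,N'\in\cD$ be such that $N\otimes N'$ is nonzero and mixed Tate. Then $N$ has an invertible summand $\Theta$, and a twist of $\Theta^{-1}$ is a summand of $N'$.
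\end{lemma}

\begin{proof} After a twist there are maps $\eta:\Lambda\to N\otimes N'$ and $\epsilon:N\otimes N'\to\Lambda$ with $\epsilon\eta=1$. In particular $-\otimes N'$ is faithful. Inserting $\eta$ next to $N$, and then contracting the old copy of $N$ with $N'$ by $\epsilon$, defines an endomorphism $\theta$ of $N$. As $\Lambda$ is compact, $\theta$ factors through a compact object. So $r(\theta)$ has finite rank, and its trace is $\epsilon\eta=1$.

Now $\theta\otimes N'$ is an endomorphism of a bigraded $\Lambda$-vector space that satisfies a polynomial equation after extension of scalars. Hence it satisfies one over $\Lambda$, and so does $\theta$. As $r(\theta)$ is not nilpotent, there is an idempotent in $\theta\Lambda[\theta]$ with nonzero realization, and its image is compact. Arguing in the same way for $N'$, we may assume that $N$ and $N'$ are dualizable.

The same construction gives an endomorphism of $N'$ of trace $1$, so $\Lambda$ is a summand of $N'\otimes N'^\vee$. Therefore $N\otimes N^\vee$ is a summand of $(N\otimes N')\otimes(N\otimes N')^\vee$, and is mixed Tate. It is thus a bigraded $\Lambda$-algebra, and it is a matrix algebra because its realization is one. A rank one idempotent of degree zero cuts out a summand $\Theta$ of $N$ with $\Theta\otimes\Theta^\vee=\Lambda$. Finally, $\Theta\otimes N'$ is nonzero and mixed Tate.
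\end{proof}

\section{Supercuspidal parameters}

The supercuspidal parameters form a union of connected components of $\Par_G$ \cite[Section X.2]{FS}. Through the motivic spectral action \cite[Theorem 6.2]{Mot}, they define a Hecke-stable direct factor $\cC_G^{\mathrm{sc}}$ of $\cC_G$. The endomorphism ring of $\Delta_\fs$ is that of $P_\fs$, so the corresponding central idempotent acts on $\Delta_\fs$ by $0$ or $1$, and $r$ decides which. Hence $\cC_G^{\mathrm{sc}}$ is the product, over the components $\fs$ with supercuspidal parameter, of their blocks with coefficients in $\cD$. These components are cuspidal by \cite[Theorem IX.7.2, Corollary IX.7.3]{FS}, and the set of them is stable under $\fs\mapsto\fs^\vee$ by \cite[Proposition IX.5.3]{FS}.

\begin{proposition}\label{prop:cusp} For $P\neq G$, the functor $\CT_P$ vanishes on $\cC_G^{\mathrm{sc}}$.
\end{proposition}

\begin{proof} By transitivity we can assume that $P$ is maximal. Let $\CT^d_P$ be the part of $\CT_P$ where the vector bundle attached to the unipotent radical has degree $d$. Objects of $\cC_G^{\mathrm{sc}}$ are supported on semistable bundles, so $\CT_P^d$ kills them for $d>0$.

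Suppose that $d$ is maximal with $\CT_P^d(A)\neq0$ for some $A\in\cC_G^{\mathrm{sc}}$. Take for $V$ the adjoint representation. Let $m>0$ be the largest amount by which some $T_{V_\theta}$ raises the degree, and let $V'$ be the sum of the $V_\theta$ that raise it by $m$. By Proposition~\ref{prop:filt}, $\CT_P^{d+m}(T_VA)$ has a filtration whose graded pieces are twists of the $T_{V_\theta}\CT_P^d(A)$ with $V_\theta\subset V'$. These $\theta$ are incomparable, so their strata are disjoint and closed, and the filtration splits. Each piece is nonzero, contradicting the choice of $d$.
\end{proof}

\begin{lemma}\label{lem:frob} Let $\mathcal A$ be a dualizable associative algebra in the homotopy category of $\cD$, with an action of a finite group $S$ such that $\mathcal A^S=\Lambda$. Let $\tau:\mathcal A\to\Lambda$ be the averaging map. Assume that the pairing $\tau(ab)$ is perfect and that $r(\mathcal A)$ is one-dimensional. Then $\mathcal A=\Lambda$.
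\end{lemma}

\begin{proof} We write identities between morphisms using elements. Let $\sum x_j\otimes y_j:\Lambda\to\mathcal A\otimes\mathcal A$ be the copairing. It satisfies
\[
\sum ax_j\otimes y_j=\sum x_j\otimes y_ja,
\]
as one sees by pairing the second factor with any $a'$: both sides give $aa'$. For $s\in S$, consider the element $e_s=\sum x_j\,s(y_j)$ of the ring $H=\Hom(\Lambda,\mathcal A)$. Then $ae_s=e_s\,s(a)$.

Let $J\subset H$ be the ideal of elements with zero realization. It is $S$-stable, and $J^S=0$ because $H^S=\Lambda$. By \cite{BI}, a nonunital $\mathbb Q$-algebra on which a finite group acts without nonzero fixed points is nilpotent. So $J$ is nilpotent. As $r(\mathcal A)$ is one-dimensional, $e_s\in1+J$. Thus $s$ acts on $\mathcal A$ by $a\mapsto e_s^{-1}ae_s$, a product of two commuting unipotent endomorphisms. Having finite order, it is the identity. Hence $\mathcal A=\mathcal A^S$.
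\end{proof}

\begin{proposition}\label{prop:sc} Assume that part {\rm (b)} of Definition~\ref{def:C} holds for $G$. Let $\fs,\ft$ be generic components of $G(E)$ with supercuspidal parameters. Then $(T_V\Delta_\fs)_\ft$ is mixed Tate for all $V$.
\end{proposition}

\begin{proof} If $\fs\neq\ft$, they lie over different connected components of $\Par_G$, by uniqueness of $\pi_\varphi$, and the motive vanishes. So let $\fs=\ft$, and let $\pi$ in $\fs$ be irreducible, with parameter $\varphi$. The block is generated by $\pi\otimes\Lambda[X]$. By \eqref{eq:twist}, it is enough to treat $T_Vi_{1!}\pi$. We can assume that $V$ is irreducible. We can also assume that it is trivial on $Z=Z(\widehat G)^{W_E}$, as otherwise $T_V$ changes the connected component of $\Bun_G$.

As in \cite[Section X.2]{FS}, let $\cC_\varphi$ be the fibre of $\cC_G$ over the point $\varphi$ of the coarse moduli space of $\Par_G$. The relevant Bernstein varieties map to their component of this space by isogenies of tori. So $\cC_\varphi$ is a product of copies of $\cD$, one for each irreducible representation with parameter $\varphi$.

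The residual gerbe of $\varphi$ is the classifying stack of an extension of $\mathbb G_m$ by $S_\varphi$. Modulo $Z$, the Tate twist in $\widehat G$ is conjugation by the half-sum of the positive coroots, so this extension splits. The spectral action therefore gives a $\cD$-linear action $\chi\mapsto\Act_\chi$ on $\cC_\varphi$ of the representations of the finite group $S=S_\varphi/Z$, and $T_V$ is a twist of $\Act_{V|_S}$. The only representation in $\fs$ with parameter $\varphi$ is $\pi$. It thus suffices to show that the multiplicity motive
\[
N_\chi=\iHom_{\cC_\varphi}(\pi,\Act_\chi\pi)\in\cD
\]
vanishes for irreducible $\chi\neq1$. By hypothesis its realization vanishes.

Let $R$ be the algebra of functions on $S$, viewed as a representation by left translation, and put $\mathcal A=N_R$. This is a dualizable algebra, on which $S$ acts through right translation, with $\mathcal A^S=N_1=\Lambda$. The self-duality of $R$ identifies $\mathcal A$ with $\iHom(\Act_R\pi,\pi)$, and identifies $\tau(ab)$ with composition. This pairing is perfect since $\cC_\varphi$ is a product of copies of $\cD$. Lemma~\ref{lem:frob} gives $\mathcal A=\Lambda$, and every $N_\chi$ is a summand of $\mathcal A$.
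\end{proof}

\section{$\Bun_P\times_{\Bun_G}\Bun_Q$}\label{sec:geom}

This section contains the geometric part of the argument, which needs no hypothesis on $G$. We begin with a local statement.

\begin{lemma}\label{lem:cells} Let $P',Q'\subset G$ be parabolics with a common Levi $L$. Let $\lambda$ be a central cocharacter of $L$ over $E$ with positive weights on the unipotent radical of $P'$, and let $\mathcal O_\lambda\subset\Gr_G$ be the $P'(\cO)$-orbit of $\xi^\lambda$. Then the $!$-pushforward $K$ of $\Lambda$ along
\[
\mathcal O_\lambda\times_{\Gr_G}\Gr_{Q'}\to\Gr_L
\]
is a Tate kernel for $L$.
\end{lemma}

\begin{proof} Work over $\Spd\,C$, and form semi-infinite orbits with respect to a Borel in $Q'$ that contains a maximal torus of $L$. We first show that the intersection of an Iwahori orbit $C_w$ in the affine flag variety with a semi-infinite orbit $S_v$ has dualizable mixed Tate $R\Gamma_c$. This is Deodhar's induction \cite{Deo}.

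Write $w=w's$ with $s$ simple and $w'$ shorter. Then $C_w$ is the complement of a section in a $\mathbb P^1$-bundle over $C_{w'}$. Over $C_{w'}\cap S_{v}$, each fibre meets one of $S_{v},S_{vs}$ in a point, and the other in the complement of this point. These points form a second section, which is equal to the first or disjoint from it. So $C_w\cap S_v$ is stratified by sections, $\mathbb A^1$-bundles and $\mathbb G_m$-bundles over similar intersections for $w'$, and the claim follows.

As $\lambda$ is central in $L$, the space $\mathcal O_\lambda$ is an Iwahori orbit, and hence the isomorphic image of some $C_w$. It follows that $K$ has dualizable mixed Tate $R\Gamma_c$ on every semi-infinite orbit of $\Gr_L$. Moreover $K$ is equivariant with bounded support. If $\Gr_{L,\mu}$ is a maximal cell in the support, then one of the semi-infinite orbits meets the support in a single point, lying in $\Gr_{L,\mu}$. So the extension by zero of $K|_{\Gr_{L,\mu}}$ is a Tate kernel. Its constant terms are dualizable and mixed Tate by \cite[Theorem 5.6]{Mot}. We can thus remove it and conclude by induction on the support.
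\end{proof}

Let $P,Q$ be standard parabolics with Levis $M,M'$. Represent each $E$-rational double coset in $W_M\backslash W/W_{M'}$ by the Tits lift $w\in G(E)$ of its shortest element. Then $M\cap wQw^{-1}\subset M$ and $M'\cap w^{-1}Pw\subset M'$ are standard parabolics. Conjugation by $w$ identifies the Levi of the second with the Levi $L=M\cap wM'w^{-1}$ of the first, respecting the pinnings \cite[Proposition 9.3.5]{Spr}.

\begin{theorem}\label{thm:geom} For $A\in\cC_M$ and $B\in\cC_{M'}$, the motive $\langle\Eis_PA,\Eis_QB\rangle$ lies in $[\mathcal S]$, where $\mathcal S$ consists of the pairings
\[
\big\langle\,\delta\otimes T_V\CT_{M\cap wQw^{-1}}A,\ T_{V'}\,w_\ast\CT_{M'\cap w^{-1}Pw}B\,\big\rangle
\]
on $\Bun_L$, for all $w$, all representations $V,V'$ of $\widehat L$, and all modulus sheaves $\delta$.
\end{theorem}

\begin{proof} By base change, the motive in question is
\[
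R\Gamma_c(\Bun_P\times_{\Bun_G}\Bun_Q,A\boxtimes B).
\]
We are free to stratify this stack, to exhaust it by open substacks, and to pass to finite Galois covers.

\emph{Step 1: Relative position.} An $S$-point of the stack defines a map from the curve $X_S$ to $P\backslash G/Q$. If $S$ is a geometric point, a dense open subset is sent into a single Bruhat cell, which is $E$-rational because $X_S$ is geometrically connected. Landing in the closure of a cell is a closed condition on $S$. So we can fix the generic position $w$. After conjugating $Q$, we assume $w=1$. Let $U_P,U_Q$ be the unipotent radicals, and put
\[
R=P\cap Q,\quad P'=RU_P,\quad Q'=RU_Q,\quad \overline P=M\cap Q,\quad\overline Q=M'\cap P .
\]
Then $P'$ and $Q'$ are parabolics with Levi $L$, with quotients $\overline P$ and $\overline Q$. The group $R$ surjects onto $\overline R=\overline P\times_L\overline Q$.

On the dense open subset there is a reduction to $R$. It gives reductions to $P'$ and $Q'$, which extend to the whole curve if $S$ is a geometric point. In Pl\"ucker coordinates, they are the saturations of fibrewise nonzero maps from line bundles to vector bundles, and these maps exist in families. The degree of the zero divisor of such a map is upper semicontinuous. Where it is constant, the divisor and the saturation exist in families, because $\Div^d$ is proper; compare the stratification of Drinfeld's compactification in \cite{HHS}. So we can pass to the stack of $G$-bundles with reductions to $P'$ and $Q'$ that generically come from a reduction to $R$. Let $\mathcal L_1,\mathcal L_2$ be the two induced $L$-bundles.

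\emph{Step 2: The divisor of poles.} Write the unipotent radical of $P'$ as $N\cdot N'$, where $N$ is the unipotent radical of $R$ and $N'$ is the product of the remaining root groups. The orbit $P'/R\cong N'$ is the intersection of its closure in $G/Q'$ with the big cell. So its boundary is the zero locus of one Pl\"ucker coordinate. This defines a map from our stack to $\bigsqcup_d\Div^d$.

Fix the multiplicities $n_1,\ldots,n_m$ of this divisor, and order its points $x_1,\ldots,x_m$. We then work over the complement $Z\subset(\Div^1)^m$ of the diagonals. After trivializing the $P'$-bundle near $x_i$, the reduction to $R$ is a point $u\in N'(B_{\mathrm{dR}})$ whose pole order is bounded in terms of $n_i$.

The bundles $\mathcal L_1$ and $\mathcal L_2$ are identified away from the $x_i$, and only finitely many relative positions at the $x_i$ occur. We fix these positions, up to the Galois action; they determine the $n_i$. We also confine $\mathcal L_1$ to a quasicompact open substack. Call the resulting stack $\mathcal Y$.

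Let $\mathcal B$ be the stack over $Z$ that classifies a $\overline P$-bundle, a $\overline Q$-bundle, and an isomorphism of their $L$-bundles away from the $x_i$, subject to the same conditions. The sheaf $A\boxtimes B$ is pulled back along the natural map $\mathcal Y\to\mathcal B$.

\emph{Step 3: Clearing the poles.} Choose $\lambda$ as in Lemma~\ref{lem:cells}. If $e$ is a trivialization of a $P'$-bundle near $x_i$, then $e\xi^{-\lambda}$ defines a modification of it. This does not depend on $e$, as $\xi^\lambda P'(\cO)\xi^{-\lambda}\subset P'(\cO)$. The modification replaces $u$ by $\xi^\lambda u\xi^{-\lambda}$, which is integral if $\lambda$ is large.

Modifying at all $x_i$, we therefore get an $R$-bundle on the whole curve. Its $L$-bundle $\mathcal L$ is the central twist of $\mathcal L_1$ by $\lambda$, and ranges over a quasicompact open $\mathcal U\subset\Bun_L$. Conversely, the original $P'$-bundle is recovered from the $R$-bundle and one point of $\mathcal O_\lambda$ for each $i$. This gives a twisted product decomposition over $Z$,
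\[
\mathcal Y=\Bun_R|_{\mathcal U}\,\widetilde\times\prod_iY_i .
\]
Here $\Omega_i\subset\Gr_L$ is the Schubert cell giving the position of $\mathcal L_2$ relative to $\mathcal L$, and $Y_i$ is its preimage in $\mathcal O_\lambda\times_{\Gr_G}\Gr_{Q'}$.

The same procedure applies to $\mathcal B$. For large $\lambda$, the lattices defined by $\mathcal L_1$ and $\mathcal L_2$ in the unipotent radicals of $\overline P$ and $\overline Q$ are contained in those defined by $\mathcal L$. So both bundles can be pushed out to bundles that induce $\mathcal L$, and together they form an $\overline R$-bundle. Thus
\[
\mathcal B=\Bun_{\overline R}|_{\mathcal U}\,\widetilde\times\prod_i\overline Y_i,\qquad\overline Y_i=\overline R(\cO)\cdot(\{\xi^\lambda\}\times\Omega_i)\subset\Gr_{\overline P}\times\Gr_{\overline Q}.
\]

We claim that $Y_i$ maps into $\overline Y_i$ for large $\lambda$. This can be checked on geometric points. Up to the action of $N(\cO)$, a point of $Y_i$ is $\xi^\lambda u^{-1}$ with $u$ as in Step 2. As $N'\subset U_P$, its image in $\Gr_{\overline P}$ is $\xi^\lambda$. The point $u^{-1}\in\Gr_G$ lies in a bounded set independent of $\lambda$. So its image in $\Gr_{\overline Q}$ has the form $vy$, where $y\in\Gr_L$, and $v$ lies in the unipotent radical and has bounded pole order. Then $\xi^\lambda v\xi^{-\lambda}$ is integral for large $\lambda$, which proves the claim.

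Hence $\mathcal Y\to\mathcal B$ is induced by $R\to\overline R$ and the $R(\cO)$-equivariant maps $Y_i\to\overline Y_i$. The fibres of $\overline Y_i\to\Omega_i$ are affine spaces, on which $N(\cO)$ acts transitively with pro-unipotent stabilizers. By equivariance, the $!$-pushforward of $\Lambda$ from $Y_i$ to $\overline Y_i$ is pulled back from an $L(\cO)$-equivariant sheaf $K_i$ on $\Omega_i$. Up to twist, $K_i$ is the $!$-pushforward of $\Lambda$ from $Y_i$ to $\Omega_i$. By Lemma~\ref{lem:cells}, its extension by zero is a Tate kernel.

\emph{Step 4: Integration.} Increase $\lambda$ until the graded pieces of the twisted group $N_{\mathcal L}$ have positive slopes over $\mathcal U$. Then $\Bun_R|_{\mathcal U}$ and $\Bun_{\overline R}|_{\mathcal U}$ are the classifying stacks of groups $\mathcal H$ and $\overline{\mathcal H}$ over $\mathcal U$, which are successive extensions of positive Banach--Colmez spaces. So $\mathcal Y=Y/\mathcal H$ and $\mathcal B=\overline Y/\overline{\mathcal H}$, where $Y$ and $\overline Y$ are the bundles over $\mathcal U\times Z$ with fibres $\prod Y_i$ and $\prod\overline Y_i$ associated with $\mathcal L$.

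A torsor $g$ under $\mathcal H$ or $\overline{\mathcal H}$ is cohomologically smooth with contractible fibres. Thus $g_!g^!=\mathrm{id}$, and $g^!$ differs from $g^\ast$ by a modulus sheaf on $\mathcal U$. Passing from $\mathcal Y$ to $Y$, then to $\overline Y$, and then to $\mathcal B$, we find a modulus sheaf $\delta$ with
\[
R\Gamma_c(\mathcal Y,A\boxtimes B)=R\Gamma_c\big(\mathcal B,(A\boxtimes B)\otimes\delta\otimes K_1\otimes\cdots\otimes K_m\big).
\]
Now push forward to the Hecke stack of $L$. This turns $A$ and $B$ into their constant terms, and gives
\[
R\Gamma_c\big(\Bun_L\times Z,\ \delta\otimes\widetilde T_\lambda^{\,m}\CT_{\overline P}A\otimes\widetilde T_{K_1}\cdots\widetilde T_{K_m}\CT_{\overline Q}B\big),
\]
where $\widetilde T_\lambda$ is given by the skyscraper kernel at $\xi^\lambda$. If we let the $2m$ legs vary independently and integrate over $\Bun_L$ first, we get an object of $\Dmot(\Div^1,\Lambda)^{\otimes2m}$. Its underlying motive is a finite successive extension of twists of objects of $\mathcal S$. The space $Z$ is a stratum of $(\Div^1)^{2m}$, so Lemma~\ref{lem:div} finishes the proof.
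\end{proof}

\section{The mixed Tate form}

We define subcategories $\cE_G,\cE_G'\subset\cC_G$ by induction on the semisimple rank:
\[
\cE_G=\big[\,\Eis_P\cE_M,\ T_V\Delta_\fs\,\big],\qquad\cE_G'=\big[\,\Eis_P\cE_M',\ T_V\Delta_{\fs^\vee}\,\big].
\]
Here $P$ runs through the proper standard parabolics, $V$ through all representations of $\widehat G$, and $\fs$ through the generic components of $G(E)$ with supercuspidal parameter. Both categories are stable under Hecke operators, by Proposition~\ref{prop:filt} and induction. They are also respected by isomorphisms of pinned groups.

\begin{theorem}\label{thm:main} Assume that $G$ satisfies $\mathrm{(C)}$. Then there are invertible motives $\Theta_\fs$ such that
\[\begin{aligned}
\cE_G&=\{A\mid A_\fs\in\Theta_\fs\otimes\cT\text{ for all }\fs\},\\
\cE_G'&=\{B\mid B_{\fs^\vee}\in\Theta_\fs^{-1}\otimes\cT\text{ for all }\fs\}.
\end{aligned}\]
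\end{theorem}

\begin{proof} By induction, the theorem holds for all proper standard Levis $M$. We record what this implies. By Lemma~\ref{lem:comp} and excision, $A$ lies in $\cE_M$ if and only if $\langle A,\cE_M'\rangle\subset\cT$, and symmetrically for $\cE'_M$. Eisenstein functors preserve both categories by definition, and hence so do constant terms. Finally, both categories are stable under tensoring with modulus sheaves and with the pullback of $\Lambda[X]$, as these operations preserve Bernstein components.

\emph{Step 1: We have $\langle\cE_G,\cE_G'\rangle\subset\cT$.} It suffices to check this on generators. For two Eisenstein series it follows from Theorem~\ref{thm:geom} and the preceding remarks, since $w$ respects the pinnings. The pairing of an Eisenstein series with a generator of the second kind vanishes by Proposition~\ref{prop:cusp}. Finally,
\[
\langle T_V\Delta_\fs,T_{V'}\Delta_{\ft^\vee}\rangle=\langle T_{V'^t\otimes V}\Delta_\fs,\Delta_{\ft^\vee}\rangle
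\]
is mixed Tate by Proposition~\ref{prop:sc}.

\emph{Step 2: Reduction to one component.} We will find, for each $\fs$, an invertible $\Theta_\fs$ with
\begin{equation}\label{eq:goal}
\Delta_\fs\otimes\Theta_\fs\in\cE_G,\qquad\Delta_{\fs^\vee}\otimes\Theta_\fs^{-1}\in\cE_G'.
\end{equation}
If \eqref{eq:goal} holds for one $\fs$, then Step 1 and Lemma~\ref{lem:comp} show that all $A\in\cE_G$ and $B\in\cE'_G$ satisfy the conditions of the theorem at this $\fs$. If it holds for all $\fs$, then Lemma~\ref{lem:comp} and excision give the opposite inclusions as well.

\emph{Step 3: Noncuspidal components.} By Lemma~\ref{lem:std} and induction, there are invertible $\Theta,\Theta'$ with $\Delta_\fs\otimes\Theta\in\cE_G$ and $\Delta_{\fs^\vee}\otimes\Theta'\in\cE_G'$. The motive $\langle\Delta_\fs,\Delta_{\fs^\vee}\rangle$ is nonzero and mixed Tate. By Step 1, $\Theta\otimes\Theta'$ is therefore a twist of $\Lambda$. This proves \eqref{eq:goal}.

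\emph{Step 4: Cuspidal components.} Let $\fs$ be cuspidal, on the basic stratum $b$, and let $\pi$ in $\fs$ be irreducible. We first find $A\in\cE_G$ and $B\in\cE'_G$ with $r(A_\fs)\neq0$ and $r(B_{\fs^\vee})\neq0$.

Suppose that the parameter of $\pi$ is not supercuspidal. By (a), some $\CT_P(i_{b!}\pi^\vee)$ has nonzero realization, and then so does its pairing with some $\Delta_\ft$ on $\Bun_M$. Take $A=\Eis_P(\Delta_\ft\otimes\Theta_\ft)$, and find $B$ in the same way. If instead the parameter $\varphi$ is supercuspidal, then by (b) the representation $\pi$ occurs in a Hecke translate of $\pi_\varphi$, which gives $A$. By adjunction, $\pi_\varphi$ occurs in some $T_Vi_{b!}\pi$. So $\langle i_{b!}\pi,T_{V^t}i_{1!}\pi_\varphi^\vee\rangle$ has nonzero realization, which gives $B$.

Let $A^0$ be the extension by zero of the supercuspidal part of the restriction of $A$ to the open semistable locus. The cone of $A^0\to A$ involves only noncuspidal components, so it lies in $\cE_G$ by Steps 2 and 3. Hence $A^0\in\cE_G$, and the same holds for its summand $A^1$ belonging to $\fs$. The category $\cE_G$ is stable under $-\otimes\Lambda[X]$, by \eqref{eq:twist}, the projection formula and induction. So $A^1\otimes\Lambda[X]\in\cE_G$.

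Let $G^1$ be the kernel of $G_b(E)\to X$. The restriction of $A^1$ to $G^1$ is a finite sum of objects $\sigma\otimes N$, with $\sigma$ an irreducible representation with compactly supported matrix coefficients and $N\in\cD$. For one of these, $r(N)\ne0$. Then $A^1\otimes\Lambda[X]$ has the summand
\[
i_{b!}\big(c\text{-}\mathrm{Ind}_{G^1}^{G_b(E)}\sigma\big)\otimes N,
\]
and this induced representation is a projective generator of $\fs$. Thus $\Delta_\fs\otimes N\in\cE_G$. In the same way, $\Delta_{\fs^\vee}\otimes N'\in\cE_G'$ for some $N'$ with $r(N')\neq0$. By Step 1, the nonzero motive $N\otimes N'$ is mixed Tate. Now Lemma~\ref{lem:tensor} gives \eqref{eq:goal}.
\end{proof}

\section{Synopsis}

It remains to deduce the statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:B}] By Theorem~\ref{thm:main}, the two definitions of $\cE_G$ agree, so it is stable under Hecke operators. Each connected component of $\Par_G$ is the quotient of an affine scheme by a reductive group. Its perfect complexes are therefore generated by the twists of the bundles attached to representations of $\widehat G$. This proves (i).

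By Lemma~\ref{lem:std}, the object $i_{b\sharp}P_\fs\otimes\Theta$ lies in $\cE_G$ for some invertible $\Theta$; for basic $b$, recall that $i_{b\sharp}=i_{b!}$. Restricting to the stratum $b$ shows that we can take $\Theta=\Theta_\fs$. These objects are compact, and for $B\in\cE_G$ the motive
\[
\iHom(i_{b\sharp}P_\fs\otimes\Theta_\fs,B)=\iHom(P_\fs,i_b^\ast B)\otimes\Theta_\fs^{-1}
\]
is mixed Tate. It vanishes for all $\fs$ only if $B=0$. So these objects generate $\cE_G$ over $\cT$, and likewise $\cC_G$ over $\cD$. It follows that $\iHom(A,B)\in\cT$ for all $A,B\in\cE_G$ with $A$ compact. Hence the functor in (ii) is fully faithful on generators, and is an equivalence. For (iii), note that maps from $rA$ to $rB$ are computed by $r\iHom(A,B)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}] We check (C). Any Levi $M$ is again a product of Weil restrictions of general linear groups. By \cite[Theorem IX.7.4, Section IX.6]{FS}, the supercuspidal representations of $M(E)$ are in bijection with the supercuspidal parameters. They are all generic, and $S_\varphi$ is the torus whose characters index the connected components of $\Bun_M$. Each $\Act_\chi$ is thus an equivalence that shifts the connected component by $\chi$. This gives (b).

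In the situation of (a), choose $V\neq0$ such that $T_Vi_{b!}\pi$ lives on the neutral connected component. It is nonzero, and its proper constant terms vanish by Proposition~\ref{prop:filt}. By Lemma~\ref{lem:std}, it is a complex of supercuspidal representations of $M(E)$. Their irreducible constituents have the same parameter as $\pi$, which is therefore supercuspidal.

Now $i_{b!}\rho\otimes\Theta_\fs$ lies in $\cE_G$, and the assertion on $T_V$ follows from Theorem~\ref{thm:B}(i). If $\ft$ lies on the stratum $b'$, then
\[
\iHom(P_\ft,i_{b'}^\ast i_{b\ast}\rho)=\iHom(i_b^\ast i_{b'\sharp}P_\ft,\rho).
\]
The object $i_b^\ast i_{b'\sharp}P_\ft$ is compact, and the motive underlying its $\fs$-part lies in $\Theta_\fs\otimes\Theta_\ft^{-1}\otimes\cT$. This gives the assertion on $i_{b\ast}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}] Let $\mathcal W$ be the extension by zero of the Gelfand--Graev representation. It is the sum of compact objects $\mathcal W_\fs$ over the generic components, and the endomorphism ring of $\mathcal W_\fs$ is the Bernstein center of $\fs$ \cite{BH}. Let $c$ be the right adjoint of the spectral action on $\mathcal W$. The $\ell$-adic conjecture says that $c$ identifies the compact objects with the coherent complexes of quasicompact support \cite[Section 1.2]{HM}.

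We first derive (C); the argument is the same for each Levi. The conjecture identifies the generic Bernstein varieties with the connected components of the coarse moduli space of parameters. On the fibre at a supercuspidal $\varphi$, it gives (b).

A parameter that is not supercuspidal can be twisted by the unramified characters of a proper Levi. So it lies on a component whose dimension exceeds the rank of $X$. Comparing dimensions, we see that generic supercuspidal representations have supercuspidal parameters.

Now let $\pi$ be as in (a). As $c(i_{b!}\pi)\neq0$, some $T_Vi_{b!}\pi$ receives a nonzero map from a shift of some $\mathcal W_\fs$. Its proper constant terms vanish, so $\fs$ is supercuspidal by Lemma~\ref{lem:std}. The parameter of $\pi$ lies on the same connected component as those of $\fs$, and this proves (a).

Next, $\mathcal W\in\cE_G$. Indeed, by Rodier's theorem, a generic component of $G(E)$ is induced from a generic supercuspidal component of a standard Levi. The latter has supercuspidal parameter, so $\Delta_\fs\in\cE_G$ by definition.

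By Theorem~\ref{thm:B}(i), acting on $\mathcal W$ thus defines a $\cT$-linear functor $\cD_{\mathrm{qc}}(\Par_G)\to\cE_G$. It preserves compact objects, as each connected component of $\Par_G$ corresponds to a single $\mathcal W_\fs$. So its right adjoint $c$ commutes with colimits, with the spectral action, and with base change along $\cT\to\cD(\Ql)$. This base change is pullback along the faithfully flat map $\mathrm{Spec}\,\Ql\to\ast/\mathbb G_m$. By Theorem~\ref{thm:B}(ii) and \cite[Corollary 4.5]{Mot}, it recovers the $\ell$-adic functor.

Coherence can be checked after this pullback, so $c$ sends compact objects to coherent complexes of quasicompact support. The induced functor $\cE_G\to\IndCoh(\Par_G)$ becomes an equivalence after pullback, and hence is an equivalence. Now tensor with $\cD$, and use Theorem~\ref{thm:B}(ii) once more.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}] Let $P_0$ be the Borel, with torus $T$. By the proof of Lemma~\ref{lem:std}, we can take $\Delta_\fs$ and $\Delta_{\ft^\vee}$ to be of the form $\Eis_{P_0}(A)$, where $A\in\cC_T$ has mixed Tate stalks. On $\Bun_T$, the Hecke operators are sums of translations. So they preserve sheaves with mixed Tate stalks, and the pairing of two such sheaves is mixed Tate. Proposition~\ref{prop:filt} and Theorem~\ref{thm:geom} now show that $\langle T_V\Delta_\fs,\Delta_{\ft^\vee}\rangle\in\cT$. We conclude by Lemma~\ref{lem:comp}.
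\end{proof}

\begin{thebibliography}{CvdHS22}

\bibitem[BG06]{BG}
A.~Braverman and D.~Gaitsgory, \emph{Deformations of local systems and Eisenstein series}, arXiv:math/0605139, 2006.

\bibitem[BH03]{BH}
C.~J. Bushnell and G.~Henniart, \emph{Generalized Whittaker models and the Bernstein center}, Amer. J. Math. \textbf{125} (2003), 513--547.

\bibitem[BI73]{BI}
G.~M. Bergman and I.~M. Isaacs, \emph{Rings with fixed-point-free group actions}, Proc. London Math. Soc. (3) \textbf{27} (1973), 69--87.

\bibitem[CvdHS22]{CvdHS}
R.~Cass, T.~van~den Hove, and J.~Scholbach, \emph{The geometric Satake equivalence for integral motives}, arXiv:2211.04832, 2022.

\bibitem[Deo85]{Deo}
V.~V. Deodhar, \emph{On some geometric aspects of Bruhat orderings. I}, Invent. Math. \textbf{79} (1985), 499--511.

\bibitem[FS21]{FS}
L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459, 2021.

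\bibitem[Ham22]{Ham}
L.~Hamann, \emph{Geometric Eisenstein series, intertwining operators, and Shin's averaging formula}, arXiv:2209.08175, 2022.

\bibitem[HHS24]{HHS}
L.~Hamann, D.~Hansen, and P.~Scholze, \emph{Geometric Eisenstein series I: finiteness theorems}, arXiv:2409.07363, 2024.

\bibitem[HI25]{HI}
L.~Hamann and N.~Imai, \emph{Dualizing complexes on the moduli of parabolic bundles}, J. Reine Angew. Math. \textbf{825} (2025), 139--183.

\bibitem[HM26]{HM}
D.~Hansen and L.~Mann, \emph{The categorical local Langlands conjecture}, arXiv:2606.00983, 2026.

\bibitem[RS21]{RS}
T.~Richarz and J.~Scholbach, \emph{The motivic Satake equivalence}, Math. Ann. \textbf{380} (2021), 1595--1653.

\bibitem[Sch24]{Berk}
P.~Scholze, \emph{Berkovich motives}, arXiv:2412.03382, 2024.

\bibitem[Sch25]{Mot}
P.~Scholze, \emph{Geometrization of the local Langlands correspondence, motivically}, arXiv preprint, 2025.

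\bibitem[Spr98]{Spr}
T.~A. Springer, \emph{Linear algebraic groups}, second ed., Birkh\"auser, 1998.

\bibitem[SW18]{SW}
W.~Soergel and M.~Wendt, \emph{Perverse motives and graded derived category $\mathcal O$}, J. Inst. Math. Jussieu \textbf{17} (2018), 347--395.

\end{thebibliography}

\end{document}
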